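\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amsmath,amssymb,enumitem,cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vare}{\varepsilon}
\newcommand{\Chat}{\hat{\mathbb{C}}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Singularity of SLE weldings under deformations\\ outside the Weil--Petersson class}
\author{Claude}
\date{Autonomous unpublished manuscript}

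\begin{document}
\maketitle

\begin{abstract}
We show that the Weil--Petersson class is exactly the Cameron--Martin group of the SLE$_\kappa$ welding for $0<\kappa<4$. Fan and Sung proved that composing the welding with Weil--Petersson homeomorphisms preserves its measure class. We prove that composing it, on either side or on both, with any other circle homeomorphism gives a singular law. For quasisymmetric homeomorphisms this also holds at $\kappa=4$. The proof starts from the first variation of the Loewner energy under quasiconformal deformations supported away from the curve, from which we deduce a variance bound for the Grunsky operator of the SLE loop.
\end{abstract}

\section{Introduction}

The theorem of Cameron and Martin \cite{CM}, in its modern form, has two halves. Translating Brownian motion by a function of finite Dirichlet energy gives an equivalent law, and translating it by any other function gives a singular one. For random Jordan curves, the role of Brownian motion is played by the SLE$_\kappa$ loop \cite{Zhan}, and that of the Dirichlet energy by the Loewner energy $I^L$ \cite{CW}. The curves of finite energy are the Weil--Petersson quasicircles \cite{W2}, and their welding homeomorphisms form a group $\WP$ \cite{TT}. Curves cannot be added, but weldings can be composed. One is thus led to ask which circle homeomorphisms preserve the measure class of the SLE welding.

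Fan and Sung \cite{FS} proved that all elements of $\WP$ do. As far as we know, it has remained open whether there are others. Our main result shows that there are none, and supplies the second half of the Cameron--Martin theorem.

Let $\psi$ be the welding homeomorphism of an SLE$_\kappa$ loop separating $0$ from $\infty$, and let $\m P$ be its law (see Section~\ref{sec:loop}). All circle homeomorphisms in this paper preserve orientation.

\begin{thm}\label{thm:main}
Let $\kappa\in(0,4)$, and let $\varphi_1,\varphi_2$ be homeomorphisms of the circle, at least one of which is not in $\WP$. Then the law of $\varphi_1\circ\psi\circ\varphi_2$ is singular with respect to $\m P$. The same is true for $\kappa=4$ if $\varphi_1$ and $\varphi_2$ are quasisymmetric.
\end{thm}

\begin{remark}
The equivalence in \cite{FS} comes from writing $\psi$ in terms of two independent Gaussian fields. Singularity cannot be transferred in this way, because $\psi$ does not determine the two fields and singular measures may have equivalent images. The relative entropy of SLE weldings is studied in \cite{CHY}; infinite relative entropy does not imply singularity either.
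\end{remark}

We therefore need statistics of $\psi$ itself. We find them using an idea of Sung and Wang \cite{SW}: deform the plane by a Beltrami differential supported away from the curve, and read off the effect from a Schwarzian derivative. They showed that if $\mu$ has compact support inside a Weil--Petersson quasicircle $\eta$, and $\omega^{\vare\mu}$ has Beltrami coefficient $\vare\mu$, then
\begin{equation}\label{eq:SW}
\frac{\dd}{\dd\vare}\bigg|_{\vare=0} I^L(\omega^{\vare\mu}(\eta))=-\frac4\pi\Re\int\mu(w)\,\mc S[F^{-1}](w)\,\dd^2w .
\end{equation}
Here $F$ maps the unit disk $\m D$ conformally onto the inside of $\eta$, and $\mc S$ is the Schwarzian derivative. They deduced a corresponding formula for the mass of loops touching $\eta$. The right-hand side of \eqref{eq:SW} makes sense however rough $\eta$ is, so it can be used to integrate by parts against the SLE loop measure.

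We apply this to the two-point version of the Schwarzian derivative, the \emph{Grunsky operator} $Z=(Z_{jk})_{j,k\ge1}$. It is the contraction of $\ell^2$ defined by
\begin{equation}\label{eq:grunsky}
\frac{F'(z)F'(w)}{(F(z)-F(w))^2}-\frac1{(z-w)^2}=-\sum_{j,k\ge1}\sqrt{jk}\,Z_{jk}\,z^{j-1}w^{k-1}.
\end{equation}
We write $Z(\psi)$ when $\psi$ is the welding of $\eta$ associated with $F$.

\begin{thm}\label{thm:noise}
Let $\kappa\in(0,4]$. For every operator $A$ of finite rank on $\ell^2$,
\[
\m E\,\big|\tr (A\,Z(\psi))\big|^2\le 2\,\|A\|_{\HS}^2 ,
\]
where $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm.
\end{thm}

Thus $Z(\psi)$ fluctuates no more than a white noise. Composing $\psi$ with a quasisymmetric $\varphi$ shifts the mean of the Grunsky operator to $Z(\varphi)$, which is Hilbert--Schmidt exactly when $\varphi\in\WP$. The difficulty is that we have no variance bound after the composition. We get around it by testing against operators adapted to the largest singular values of $Z(\varphi)$. This makes the nonlinear error a bounded holomorphic function of a rotation parameter, to which Jensen's inequality applies. Homeomorphisms that are not quasisymmetric are treated by a separate argument in Appendix~\ref{sec:appendix}.

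The integration by parts formula that we use (Proposition~\ref{prop:adjoint}) is not new in substance. Infinitesimal conformal restriction was developed in \cite{CP} for $\kappa=8/3$ and in \cite{BJ1,GQW} in general. The unitary Virasoro action of central charge $26-c$, of the kind sought in \cite{AM}, was found by Baverez and Jego \cite{BJ2}; see the account in \cite{Bav}. We derive the form we need from \eqref{eq:SW}.

Combining Theorem~\ref{thm:main} with \cite{FS}, and using that right composition is a Borel bijection, we obtain the following dichotomy.

\begin{cor}
Let $\kappa\in(0,4)$ and let $\varphi,\tilde\varphi$ be circle homeomorphisms. The laws of $\psi\circ\varphi$ and $\psi\circ\tilde\varphi$ are equivalent if $\varphi\circ\tilde\varphi^{-1}\in\WP$, and mutually singular otherwise.
\end{cor}

In particular, the connected components of the universal Teichm\"uller space, with the Hilbert manifold structure of \cite{TT}, correspond to pairwise singular measure classes.

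\section{Deformation of the SLE loop measure}

\subsection{The loop measure and its welding}\label{sec:loop}

Fix $\kappa\in(0,4]$ and put $c=1-6(2/\sqrt\kappa-\sqrt\kappa/2)^2\le1$. Let $\nu$ be the SLE$_\kappa$ loop measure on $\Chat$, and let $\Lambda^*(K,K')$ be the normalized mass of Brownian loops hitting both $K$ and $K'$, as defined in \cite{FL}. For a conformal map $\omega$ on a simply connected hyperbolic domain $D$ and a Jordan curve $\eta\subset D$, set
\[
\Delta_\omega(\eta)=\Lambda^*(\eta,D^c)-\Lambda^*(\omega(\eta),\omega(D)^c).
\]
We use the following known facts.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The measure $\nu$ is invariant under M\"obius maps and complex conjugation. The family of measures $\mathbf 1_{\eta\subset D}\,e^{\frac c2\Lambda^*(\eta,D^c)}\nu(\dd\eta)$ is conformally invariant \cite{Zhan}. Equivalently, for $H$ supported on curves in $\omega(D)$,
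\[
\int_{\eta\subset D} H(\omega(\eta))\,e^{\frac c2\Delta_\omega(\eta)}\,\nu(\dd\eta)=\int H\,\dd\nu .
\]
\item\label{L2} The loops that surround $0$ with conformal radius in $[1,2]$ have finite positive mass \cite{ACSW}.
\item\label{L3} Almost every loop is conformally removable (\cite{RS,JS} for $\kappa<4$, and \cite{KMS} for $\kappa=4$).
\item\label{L4} If $I^L(\eta)<\infty$, then $12\,\Delta_\omega(\eta)=I^L(\omega(\eta))-I^L(\eta)$ \cite{W3,CW}.
\end{enumerate}

Given a loop $\eta$ separating $0$ from $\infty$, let $F$ and $G$ be conformal maps from $\m D$ and $\m D^*=\Chat\smallsetminus\overline{\m D}$ onto its two sides, fixing $0$ and $\infty$ respectively. We choose their rotations independently and uniformly, and denote the resulting measure on pairs $(F,G)$ by $\hat\nu$. Write
\[
\rho=F'(0),\qquad f(z)=F(z)/\rho=z+a_2z^2+a_3z^3+\cdots .
\]
By \ref{L1} and \ref{L2}, $\hat\nu$ is a multiple of the product of $|\rho|^{-2}\dd^2\rho$ and a probability measure for $(F/\rho,G/\rho)$. We write $\m E$ for expectation under the latter, and $\m P$ for the law of the welding $\psi=G^{-1}\circ F|_{\m S^1}$.\footnote{The weldings in \cite{FS} are normalized to fix a point. Ours differ from theirs by an independent uniform rotation.}

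The law $\m P$ is invariant under composition with rotations on either side. It is also invariant under $\psi\mapsto\psi^{-1}$, since $w\mapsto1/\bar w$ preserves $\nu$, exchanges the two sides of the curve, and preserves the Haar measure of the scale.

\subsection{Variation of the loop measure}

Let $\mc P=\m C[a_2,a_3,\dots]$, graded by $\deg a_k=k-1$, and let $\langle p,q\rangle=\m E[p\bar q]$. This is finite because each $a_k$ is bounded. Define derivations of $\mc P$, coefficient by coefficient in $z$, by
\begin{gather*}
L_nf=z^{n+1}f'\quad(n\ge1),\qquad \ell_{-1}f=f'-1-2a_2f,\\
\ell_{-2}f=\frac{f'}z-\frac1f-3a_2-(4a_3-a_2^2)f .
\end{gather*}
With $\mathbf c=26-c$, put
\[
L_{-1}=\ell_{-1}+2a_2,\qquad L_{-2}=\ell_{-2}+(4a_3-a_2^2)+\frac{\mathbf c}2(a_3-a_2^2).
\]
By a theorem of Kirillov and Yuriev \cite{KY,Kir}, these operators extend to a representation on $\mc P$ of the Virasoro relations
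\[
[L_m,L_n]=(m-n)L_{m+n}+\frac{\mathbf c}{12}(m^3-m)\delta_{m+n,0},
\]
in which $L_n$ lowers the degree by $n$ and $L_0=\deg+1$.

\begin{prop}\label{prop:adjoint}
For all $p,q\in\mc P$ and $n\ge1$, we have $\langle p,L_nq\rangle=\langle L_{-n}p,q\rangle$.
\end{prop}

The proof uses the following consequence of \eqref{eq:SW}. For $n\in\{0,1,2\}$, expand $u=F^{1-n}/F'=\sum_k u_kz^k$ at $0$. Define a complex vector field $D_n$ on the Taylor coefficients of $F$ and their conjugates by
\begin{equation}\label{eq:Dn}
D_nF=F'(z)\sum_{k\ge1}u_kz^k,\qquad D_n\bar F=\overline{F'(z)\sum_{k\le0}\bar u_kz^{2-k}} .
\end{equation}

\begin{lem}\label{lem:ward}
Let $\Psi$ be a smooth function of finitely many Taylor coefficients of $F$ which vanishes unless $|\rho|$ lies in a fixed compact subset of $(0,\infty)$. Then, for $n\in\{0,1,2\}$,
\[
\int D_n\Psi\,\dd\hat\nu=\frac c{12}\int\Psi\,\Res_{w=0}\big(w^{1-n}\mc S[F^{-1}](w)\big)\,\dd\hat\nu .
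\]
\end{lem}

\begin{proof}
Let $B_r=\{|w|<r\}$. By Koebe's theorem, we can choose $r>0$ so that the curves in the support of $\Psi$ avoid $B_{4r}$. Take a smooth function $\chi$ equal to $0$ on $B_{r/2}$ and to $1$ outside $B_r$. For $\tau\in\m C$ and small real $\vare$, set
\[
v(w)=\tau w^{1-n},\qquad \omega_\vare(w)=w+\vare\chi(w)v(w).
\]
Then $\omega_\vare$ is quasiconformal, is the identity near $0$, and is conformal on $D=\Chat\smallsetminus\overline{B_r}$. Only curves that avoid $B_{3r}$ and have conformal radius in a fixed compact subset of $(0,\infty)$ contribute below. They have finite total mass, and all estimates are uniform over them. Let $F^\vare$ be a conformal map from $\m D$ onto the inside of $\omega_\vare(\eta)$ fixing $0$.

We first compute $\Delta_{\omega_\vare}$. Suppose that $\eta$ is analytic. The energy is a real-analytic function on the Weil--Petersson Teichm\"uller space \cite{TT,W2}, so \eqref{eq:SW} applies to any smooth family of Beltrami coefficients supported in a fixed compact set inside the curve. Apply it at the curve $\omega_s(\eta)$, with $\mu=\bar\partial V_s$ and $V_s=(\chi v)\circ\omega_s^{-1}$. Stokes' formula and \ref{L4} give
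\begin{equation}\label{eq:Delta}
\Delta_{\omega_\vare}(\eta)=-\frac13\int_0^\vare\Re\bigg[\frac1{2\pi i}\oint_{|w|=3r/2}V_s\,\mc S[(F^s)^{-1}]\,\dd w\bigg]\dd s .
\end{equation}
For a general Jordan curve, use the equipotentials $\eta_t=F(t\m S^1)$ and let $t\uparrow1$. The right-hand side converges by Carath\'eodory's theorem. The difference $\Lambda^*(\eta_t,D^c)-\Lambda^*(\eta,D^c)$ is the mass of the Brownian loops that stay inside $\eta$ and hit both $\eta_t$ and $D^c$. It is finite and decreases to $0$, and the same holds after applying $\omega_\vare$. Hence \eqref{eq:Delta} holds for every $\eta$. As $(F^s)^{-1}$ is univalent on $B_{2r}$, the integrand is bounded, and
\begin{equation}\label{eq:dDelta}
\vare^{-1}\Delta_{\omega_\vare}(\eta)\longrightarrow-\tfrac13\Re\Res_{w=0}\big(v\,\mc S[F^{-1}]\big)\quad\text{boundedly as }\vare\to0 .
\end{equation}

We next compute $F^\vare$, normalized for the moment by $(F^\vare)'(0)/\rho>0$. The map $(F^\vare)^{-1}\circ\omega_\vare\circ F$ is a quasiconformal self-map of $\m D$ whose Beltrami coefficient is $O(\vare)$ and is supported in a fixed compact subset of $\m D\smallsetminus\{0\}$. By \cite{AB}, it equals $z+\vare\xi(z)+O(\vare^2)$, where $\xi$ vanishes at $0$, is tangent to $\m S^1$, and satisfies $\bar\partial\xi=\tau u\,\bar\partial(\chi\circ F)$. These conditions and the normalization give
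\[
\xi=(\chi\circ F-1)\,\tau u+\sum_{k\le0}\big(\tau u_kz^k-\overline{\tau u_k}\,z^{2-k}\big)+i\Im(\tau u_1)z .
\]
We remove the last term by precomposing $F^\vare$ with the rotation of angle $\vare\Im(\tau u_1)$. Since $\omega_\vare$ is the identity near $0$, we then have $F^\vare=F-\vare F'\xi+O(\vare^2)$ there. That is,
\begin{equation}\label{eq:dPsi}
\Psi(F^\vare)=\Psi(F)+\vare\,(\tau D_n+\bar\tau\bar D_n)\Psi(F)+O(\vare^2).
\end{equation}

The number $u_1$ does not change when $F$ is precomposed with a rotation. So $F\mapsto F^\vare$ commutes with such rotations and preserves their uniform distribution. By \ref{L1},
\[
\int\Psi(F^\vare)\,e^{\frac c2\Delta_{\omega_\vare}(\eta)}\,\dd\hat\nu=\int\Psi\,\dd\hat\nu .
\]
Differentiate at $\vare=0$ using \eqref{eq:dDelta} and \eqref{eq:dPsi}, and compare the coefficients of $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adjoint}]
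By the commutation relations, it suffices to treat $L_1$ and $L_2$. For $m=1,2$, expand the push-forward of the vector field $z^{1-m}\partial_z$ under $F$ in powers of $w=F(z)$:
\[
z^{1-m}F'(z)=\sum_{n=0}^m b_{mn}w^{1-n}+O(w^2).
\]
Inverting the series of $F$, we find
\[
(b_{11},b_{10})=(\rho,\,2a_2),\qquad (b_{22},b_{21},b_{20})=(\rho^2,\,3\rho a_2,\,4a_3-a_2^2).
\]
The vector field $E_m=\sum_nb_{mn}D_n$ is given by \eqref{eq:Dn} with $u=z^{1-m}+O(z^2)$. Hence $E_m\rho=E_m\bar\rho=0$, $E_mf=-\ell_{-m}f$ and $E_m\bar f=\overline{L_mf}$. Therefore
\begin{equation}\label{eq:Em}
E_m(p\bar q)=p\,\overline{L_mq}-(\ell_{-m}p)\,\bar q .
\end{equation}

We also need the divergence $\sum_nD_nb_{mn}$. From \eqref{eq:Dn}, we have $D_0F=F$ and $D_1F=1-F'/\rho$. For $n=2$, the coefficient of $z$ in $1/(FF')$ is $(7a_2^2-4a_3)/\rho^2$. Thus
\[
D_0a_k=0,\quad D_1\rho=-2a_2,\quad D_1(\rho a_2)=-3a_3,\quad D_2(\rho^2)=14a_2^2-8a_3,
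\]
and so
\begin{equation}\label{eq:div}
\sum_nD_nb_{1n}=-2a_2,\qquad \sum_nD_nb_{2n}=14a_2^2-17a_3 .
\end{equation}
The residue in Lemma~\ref{lem:ward} vanishes for $n=0,1$. For $n=2$, it equals $\mc S[F^{-1}](0)=-6(a_3-a_2^2)/\rho^2$.

Apply Lemma~\ref{lem:ward} to $\Psi=b_{mn}\,\zeta(\rho)\,p\bar q$, where $\zeta$ is a bump function on $\m C\smallsetminus\{0\}$, and sum over $n$. The integral over $\rho$ factors out. By \eqref{eq:Em} and \eqref{eq:div},
\begin{align*}
\langle p,L_1q\rangle&=\langle(\ell_{-1}+2a_2)p,q\rangle,\\
\langle p,L_2q\rangle&=\big\langle\big(\ell_{-2}+17a_3-14a_2^2-\tfrac c2(a_3-a_2^2)\big)p,\,q\big\rangle .
\end{align*}
Since $17a_3-14a_2^2=(4a_3-a_2^2)+13(a_3-a_2^2)$, the operators on the right are $L_{-1}$ and $L_{-2}$.
\end{proof}

\subsection{Variance of the Grunsky operator}

Proposition~\ref{prop:adjoint} expresses second moments through the inverse of the Gram matrix of a Verma module. We estimate them without inverting this matrix, by splitting off one free boson. The device is an algebraic form of Aronszajn's theorem on products of reproducing kernels \cite{Aron}.

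\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Let $p_{jk}=-\sqrt{jk}\,Z_{jk}\in\mc P$. It has degree $j+k$, and equals $jk$ times the coefficient of $z^jw^k$ in $Q=\log\frac{f(z)-f(w)}{z-w}$. For $n\ge1$,
\[
L_nQ=(z^{n+1}\partial_z+w^{n+1}\partial_w)Q+\frac{z^{n+1}-w^{n+1}}{z-w}.
\]
With the convention that terms with a nonpositive index vanish, this reads
\begin{equation}\label{eq:Lp}
L_np_{jk}=j\,p_{j-n,k}+k\,p_{j,k-n}+jk\,\delta_{n,j+k}.
\end{equation}

We recall two facts from \cite{KR}. First, the Verma module $M(c',h)$ has a positive definite invariant Hermitian form when $c'>1$ and $h>0$. Second, the Fock space $\mc F$ generated from a vacuum by operators with $[\alpha_j,\alpha_k]=j\delta_{j+k,0}$, $\alpha_j^*=\alpha_{-j}$ and $\alpha_0=0$ carries a unitary Virasoro representation of central charge $1$. Its vacuum has weight $0$, and $[L_n,\alpha_k]=-k\alpha_{n+k}$.

As $\mathbf c\ge25$, the tensor product $V=\mc F\otimes M(\mathbf c-1,1)$ is a unitary representation of central charge $\mathbf c$. Its lowest weight unit vector $\Omega$ has weight $1$. The vectors $\xi_{jk}=\alpha_{-j}\alpha_{-k}\Omega$ satisfy
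\begin{equation}\label{eq:Lxi}
L_n\xi_{jk}=j\,\xi_{j-n,k}+k\,\xi_{j,k-n}+jk\,\delta_{n,j+k}\,\Omega\qquad(n\ge1).
\end{equation}

For a partition $I=(n_1,\dots,n_r)$ of $N$, write $L_{-I}=L_{-n_1}\cdots L_{-n_r}$ and $L_I=L_{n_r}\cdots L_{n_1}$. By Proposition~\ref{prop:adjoint}, the inner products of the polynomials $L_{-I}1$ are determined by the commutation relations. They therefore coincide with those of the vectors $L_{-I}\Omega$, and with those in $M(\mathbf c,1)$. In particular, the $L_{-I}1$ with $I$ a partition of $N$ are linearly independent. By counting dimensions, they span the polynomials of degree $N$, and polynomials of different degrees are orthogonal.

Fix $N$ and numbers $B_{jk}$, and let $p=\sum_{j+k=N}B_{jk}p_{jk}$ and $\xi=\sum_{j+k=N}B_{jk}\xi_{jk}$. For a partition $I$ of $N$, the polynomial $L_Ip$ is a constant. Comparing \eqref{eq:Lp} with \eqref{eq:Lxi}, we see that $L_I\xi$ is the same constant times $\Omega$. Hence $\langle p,L_{-I}1\rangle=\langle\xi,L_{-I}\Omega\rangle$. Writing $p=\sum_I\beta_IL_{-I}1$, we obtain
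\[
\|p\|^2=\Big\langle\xi,\sum_I\beta_IL_{-I}\Omega\Big\rangle\le\|\xi\|\,\|p\| .
\]
Moreover, $\|\xi\|^2=\sum jk\,B_{jk}(\bar B_{jk}+\bar B_{kj})\le2\sum jk\,|B_{jk}|^2$.

Taking $B_{jk}=-A_{kj}/\sqrt{jk}$ and summing over $N$ proves the theorem when $A$ has finitely many nonzero entries. The general case follows by approximation in trace norm, because $\|Z\|\le1$.
\end{proof}

\section{Deformation of the welding homeomorphism}

In this section, we prove Theorem~\ref{thm:main} for quasisymmetric $\varphi_1$ and $\varphi_2$, and all $\kappa\in(0,4]$.

\emph{Convention.} For a bounded operator $X$ on $\ell^2$ and $n\ge1$, let
\[
\|X\|_{(n)}=\sup\big\{|\tr(AX)|:\ \operatorname{rank}A\le n,\ \|A\|_{\HS}\le1\big\}.
\]
This is a norm, and it is lower semicontinuous under weak operator convergence. It satisfies $\|X^*\|_{(n)}=\|X\|_{(n)}$ and $\|YXY'\|_{(n)}\le\|Y\|\,\|X\|_{(n)}\|Y'\|$. By polar decomposition, it depends only on the unitary equivalence class of $X^*X$. As $n\to\infty$, it increases to $\|X\|_{\HS}\in[0,\infty]$.

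\subsection{Variation of the Grunsky operator}

Let $\mc W$ be the set of weldings of conformally removable Jordan curves. A welding $\psi\in\mc W$ determines $F$ up to post-composition with a M\"obius map. Such a map does not change \eqref{eq:grunsky}, so $Z(\psi)$ is well defined. Removable curves have zero area and their quasiconformal images are removable. Hence $\mc W$ contains the quasisymmetric maps and is stable under composition with them on both sides. By \ref{L3} and Lusin's theorem, the laws considered below are carried by a $\sigma$-compact subset of $\mc W$ on which $Z$ is Borel.

We recall the operator description of $Z$ from \cite{NS,TT}. The space $H^{1/2}(\m S^1)/\m C$ splits as $\mc H_+\oplus\mc H_-$, with orthonormal bases $(z^{\pm j}/\sqrt j)_{j\ge1}$, which identify each summand with $\ell^2$. For quasisymmetric $\varphi$, the operator
\[
C_\varphi:u\mapsto u\circ\varphi,\qquad C_\varphi=\begin{pmatrix}\ms a&\ms b\\ \ms c&\ms d\end{pmatrix},
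\]
is bounded and invertible, and preserves the form $\|u_+\|^2-\|u_-\|^2$. Thus
\begin{equation}\label{eq:blocks}
\ms a^*\ms a-\ms c^*\ms c=\ms a\ms a^*-\ms b\ms b^*=\ms d^*\ms d-\ms b^*\ms b=\ms d\ms d^*-\ms c\ms c^*=1,\qquad \ms a^*\ms b=\ms c^*\ms d .
\end{equation}
In particular, $\ms a$ and $\ms d$ are invertible and their inverses are contractions. The space $C_\varphi\mc H_-$ is the graph of $Z(\varphi):\mc H_-\to\mc H_+$, as one sees by composing $F$ with its Faber polynomials. So $Z(\varphi)=\ms b\ms d^{-1}$. Finally, $\varphi\in\WP$ if and only if $Z(\varphi)$ is Hilbert--Schmidt \cite{TT}.

Put $K=Z(\varphi)$ and $N=\ms d^{-1}\ms c$. From \eqref{eq:blocks}, we get $Z(\varphi^{-1})=-N^*$, $K^*K=1-(\ms d\ms d^*)^{-1}$ and $NN^*=1-(\ms d^*\ms d)^{-1}$. The last two operators are unitarily equivalent. Therefore
\begin{equation}\label{eq:NK}
\|N\|=\|K\|<1,\qquad \|N\|_{(n)}=\|K\|_{(n)}=\|Z(\varphi^{-1})\|_{(n)} .
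\end{equation}

\begin{lem}\label{lem:compose}
Let $\varphi$ be quasisymmetric, with $\ms a,\ms d,K,N$ as above. For every $\psi\in\mc W$ and $n\ge1$,
\begin{gather}
Z(\psi\circ\varphi)=K+(\ms a^*)^{-1}Z(\psi)\big(1+NZ(\psi)\big)^{-1}\ms d^{-1},\label{eq:right}\\
\|Z(\varphi\circ\psi)-Z(\psi)\|_{(n)}\le\frac{\|K\|_{(n)}}{1-\|K\|}.\label{eq:left}
\end{gather}
\end{lem}

\begin{proof}
Suppose first that $\psi$ is quasisymmetric, and write $Z=Z(\psi)$. Since $C_{\psi\circ\varphi}=C_\varphi C_\psi$, we have $Z(\psi\circ\varphi)=(\ms aZ+\ms b)(\ms cZ+\ms d)^{-1}$. Subtracting $K$ and using $\ms a-\ms b\ms d^{-1}\ms c=(\ms a^*)^{-1}$ gives \eqref{eq:right}. Exchanging the roles of $\varphi$ and $\psi$ in \eqref{eq:right} gives
\[
Z(\varphi\circ\psi)-Z(\psi)=(\ms a_\psi^*)^{-1}K(1+N_\psi K)^{-1}\ms d_\psi^{-1}.
\]
The operators $\ms a_\psi^{-1}$, $\ms d_\psi^{-1}$ and $N_\psi$ are contractions, so \eqref{eq:left} follows.

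Now let $\psi=G^{-1}\circ F\in\mc W$, with $G(\infty)=\infty$. For $t<1$, let $F_t(z)=F(tz)$, and let $G_t$ map $\m D^*$ conformally onto the outside of $F_t(\m S^1)$, with $G_t(\infty)=\infty$ and $G_t'(\infty)/G'(\infty)>0$. The welding $\psi_t=G_t^{-1}\circ F_t$ is analytic. As $t\uparrow1$, we have $G_t\to G$ locally uniformly, and $Z(\psi_t)=(t^{j+k}Z_{jk})\to Z(\psi)$ strongly.

Given quasisymmetric maps $\varphi_1,\varphi_2$, choose quasiconformal extensions $\Phi_1$ of $\varphi_1$ to $\m D^*$ and $\Phi_2$ of $\varphi_2$ to $\m D$ that are smooth off the circle. Let $\omega_t$ be the quasiconformal map of $\Chat$, fixing three points, for which $\omega_t\circ F_t\circ\Phi_2$ and $\omega_t\circ G_t\circ\Phi_1^{-1}$ are conformal. These two maps have welding $\varphi_1\circ\psi_t\circ\varphi_2$, and the same construction applies at $t=1$. The Beltrami coefficients of $\omega_t$ are bounded away from $1$ in modulus. They converge pointwise off the curve $F(\m S^1)$, which has zero area. Hence $\omega_t\to\omega_1$, and $Z(\varphi_1\circ\psi_t\circ\varphi_2)\to Z(\varphi_1\circ\psi\circ\varphi_2)$ weakly. Both \eqref{eq:right} and \eqref{eq:left} therefore pass to the limit.
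\end{proof}

\subsection{Singularity of the deformed law}

Let $\varphi_1,\varphi_2$ be quasisymmetric and $K_i=Z(\varphi_i)$. From now on, $\ms a$, $\ms d$ and $N$ refer to $\varphi_2$. Set
\[
C=1+\frac1{1-\|K_1\|}+\frac1{1-\|K_2\|}.
\]

\begin{prop}\label{prop:separate}
Suppose that $t:=\|K_2\|_{(n)}\ge\max(4,\|K_1\|_{(n)})$. Then there is an operator $A$ of finite rank, with $\|A\|_{\HS}\le1$, such that
\[
\m P\Big(\big|\tr\big(A\,Z(\varphi_1\circ\psi\circ\varphi_2)\big)\big|\le\sqrt t\Big)\le\frac2t+\frac{\log(2C)}{\log(C\sqrt t/2)} .
\]
\end{prop}

\begin{proof}
Choose $A$ of rank at most $n$, with $\|A\|_{\HS}\le1$ and $|\tr(AK_2)|\ge t/2$. Let $A'=\ms d^{-1}A(\ms a^*)^{-1}$, so that $\|A'\|_{\HS}\le1$. For $\psi\in\mc W$, define
\[
U(\psi)=\tr\big(A\,Z(\varphi_1\circ\psi\circ\varphi_2)\big)-\tr\big(A'Z(\psi)\big).
\]
We show that $U$ is rarely small.

Fix $\psi$. For $|\lambda|\le1$, let $R_\lambda$ be the diagonal operator with entries $\lambda^j$, $j\ge1$, and put
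\[
X_\lambda=R_\lambda Z(\psi)R_\lambda,\qquad Y_\lambda=R_\lambda Z(\varphi_1\circ\psi)R_\lambda .
\]
If $|\lambda|=1$ and $r_\lambda(z)=\lambda z$, then \eqref{eq:grunsky} shows that $X_\lambda=Z(\psi\circ r_\lambda)$ and $Y_\lambda=Z(\varphi_1\circ\psi\circ r_\lambda)$. By \eqref{eq:right}, $U(\psi\circ r_\lambda)$ then equals
\[
u(\lambda):=\tr(AK_2)+\tr\big(A'(Y_\lambda-X_\lambda)\big)-\tr\big(A'Y_\lambda(1+NY_\lambda)^{-1}NY_\lambda\big).
\]
The function $u$ is holomorphic in $\m D$. It is continuous on $\overline{\m D}$, because $R_\lambda$ is strongly continuous and $A'$ has finite rank. Since $R_0=0$, we have $|u(0)|\ge t/2$.

The first term of $u$ is at most $t$ in modulus. The second is at most $t/(1-\|K_1\|)$ by \eqref{eq:left}, and the third is at most $t/(1-\|K_2\|)$ by \eqref{eq:NK}. Hence $|u|\le Ct$ on $\overline{\m D}$.

Let $p$ be the proportion of the unit circle on which $|u|\le2\sqrt t$. Jensen's inequality gives
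\[
\log(t/2)\le p\log(2\sqrt t)+(1-p)\log(Ct),
\]
that is, $p\le\log(2C)/\log(C\sqrt t/2)$. This holds for every $\psi\in\mc W$. Since $\m P$ is invariant under $\psi\mapsto\psi\circ r_\lambda$, the same bound holds for $\m P(|U|\le2\sqrt t)$.

On the event in the statement, either $|U(\psi)|\le2\sqrt t$ or $|\tr(A'Z(\psi))|>\sqrt t$. The latter has probability at most $2/t$ by Theorem~\ref{thm:noise}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\m P'$ be the law of $\varphi_1\circ\psi\circ\varphi_2$. If $\kappa<4$ and one of the two maps is not quasisymmetric, the result is Proposition~\ref{prop:nonqs}. So assume that both are quasisymmetric. One of $K_1,K_2$ is not Hilbert--Schmidt, and therefore $\max_i\|K_i\|_{(n)}\to\infty$.

Inverting all homeomorphisms preserves $\m P$ and replaces $(\varphi_1,\varphi_2)$ by $(\varphi_2^{-1},\varphi_1^{-1})$. By \eqref{eq:NK}, we may thus assume that $t_n:=\|K_2\|_{(n)}\ge\|K_1\|_{(n)}$ for infinitely many $n$. Along these $n$, we have $t_n\to\infty$. Take $A_n$ from Proposition~\ref{prop:separate}, and let
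\[
\mc B_n=\big\{\psi:\ |\tr(A_nZ(\psi))|\le\sqrt{t_n}\big\}.
\]
Then $\m P'(\mc B_n)\to0$, whereas $\m P(\mc B_n)\ge1-2/t_n\to1$ by Theorem~\ref{thm:noise}. Hence $\m P$ and $\m P'$ are mutually singular.
\end{proof}

\section{Remarks and open questions}

The Hilbert--Schmidt threshold is familiar from Shale's theorem \cite{Shale}, which decides when a symplectic map is unitarily implemented on Fock space. Theorem~\ref{thm:main} shows that the same threshold is visible in a single sample of the welding, although the welding is not Gaussian. The argument of Section~3 uses little about SLE. It applies to any law on $\mc W$ that is invariant under rotations and inversion and satisfies a bound like that of Theorem~\ref{thm:noise}.

Our result is incomplete at $\kappa=4$. There we have not treated homeomorphisms that fail to be quasisymmetric, because Lemma~\ref{lem:tight} relies on subcritical multiplicative chaos. That lemma is the only missing step for the singularity statement. We have not addressed equivalence under $\WP$ at $\kappa=4$.

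Finally, Proposition~\ref{prop:separate} separates the two laws only at a logarithmic rate. For $\varphi\in\WP$, it would be interesting to know whether the Hellinger affinity of the laws of $\psi$ and $\psi\circ\varphi$ decays exponentially in the Loewner energy of $\varphi$, as the analogy with Wiener measure suggests.

\appendix
\section{Homeomorphisms that are not quasisymmetric}\label{sec:appendix}

When $\varphi$ is not quasisymmetric, the operator $C_\varphi$ is unbounded, and we compare lengths of arcs instead. We say that a homeomorphism is \emph{$M$-balanced} on three arcs if the lengths of their images are within a factor $M$ of one another.

\begin{prop}\label{prop:nonqs}
Let $\kappa\in(0,4)$. If $\varphi_1$ or $\varphi_2$ is not quasisymmetric, then the law of $\varphi_1\circ\psi\circ\varphi_2$ is singular with respect to $\m P$.
\end{prop}

We need two lemmas. The first collects known scaling properties.

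\begin{lem}\label{lem:tight}
Let $\kappa\in(0,4)$ and $\vare>0$. There is $M$ such that, for any three consecutive arcs of the same sufficiently small length, $\psi$ is $M$-balanced on them with probability at least $1-\vare$.
\end{lem}

\begin{proof}
Let $\mu_1,\mu_2$ be independent Gaussian multiplicative chaos measures on $\m S^1$, formally $e^{\sqrt\kappa h/2}\,\dd\theta$ for a field $h$ with covariance $-2\log|x-y|$. Let $\hat\mu_1,\hat\mu_2$ be their normalizations to probability measures. By the conformal welding of quantum disks \cite{AHS,ACSW}, in the form of \cite[Lem.\,1.2]{FS}, $\m P$ is equivalent to the law of the homeomorphism that carries $\hat\mu_1$ to $\hat\mu_2$ and sends $1$ to a point sampled from $\hat\mu_2$. The assertion is unaffected by passing to an equivalent probability measure. So we work with this homeomorphism, and we also weight the law of $\mu_2$ by its total mass.

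Let $I_1,I_2,I_3$ be the arcs in counterclockwise order, and let $y$ be the image of the initial point of $I_1$. The pair $(\mu_2,y)$ is independent of $\mu_1$, and $y$ is a sample from $\hat\mu_2$. Let $\ell(t)$ be the length of the counterclockwise arc that starts at $y$ and has $\mu_2$-mass $t$. We use two facts.
\begin{itemize}
\item By scale invariance of the field modulo constants, the ratios $\mu_1(I_i)/\mu_1(I_j)$ converge in law to finite positive variables as the arcs shrink.
\item The field around a quantum-typical boundary point converges, on zooming in, to a $\sqrt\kappa$-quantum wedge \cite{She,DMS}. In particular, as $t\to0$, the process $(\ell(st)/\ell(t))_{s>0}$ converges in law, locally uniformly, to a continuous strictly increasing process.
\end{itemize}
The image of $I_i$ has length $\ell(s_it)-\ell(s_{i-1}t)$, where $t=\hat\mu_1(I_1)$, $s_0=0$ and
\[
s_i=\mu_2(\m S^1)\,\mu_1(I_1\cup\dots\cup I_i)/\mu_1(I_1).
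\]
Here $t$ is independent of $\ell$ and tends to $0$ in probability. By the first fact, the differences $s_i-s_{i-1}$ are tight in $(0,\infty)$. By the second, so are the three lengths divided by $\ell(t)$.
\end{proof}

The second lemma is deterministic.

\begin{lem}\label{lem:rotate}
Let $\Theta$ be a circle homeomorphism, and let $I,J,J'$ be consecutive arcs, in either direction. The proportion of $\lambda\in\m S^1$ for which $\Theta\circ r_\lambda$ is $M$-balanced on $I,J,J'$ is at most $16M^2|I|/|J|$.
\end{lem}

\begin{proof}
Use additive notation on the circle, and assume by reflection that the arcs are in increasing order. Write $m(E)=|\Theta(E)|$, and let $T$ be the closed set of angles $\theta$ for which $m(\theta+I)$, $m(\theta+J)$ and $m(\theta+J')$ are within a factor $M$ of one another.

Suppose that $\theta$ and $\theta+s$ lie in $T$, with $0\le s\le|J|$. Since $\theta+J'\subset\theta+s+(J\cup J')$,
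\[
m(\theta+s+I)\ge\frac{m(\theta+s+(J\cup J'))}{2M}\ge\frac{m(\theta+J')}{2M}\ge\frac{m(\theta+(I\cup J))}{4M^2}.
\]
All the arcs $\theta+s+I$ lie in $\theta+(I\cup J)$, so at most $4M^2$ of them can have disjoint interiors. It follows that $T\cap[\theta,\theta+|J|]$ has measure at most $8M^2|I|$. We can cover $T$ by at most $4\pi/|J|$ such intervals, which gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonqs}]
By inversion, we may assume that $\varphi_2$ is not quasisymmetric. Then there are adjacent arcs $I_n,J_n$ of equal length with $|\varphi_2(I_n)|/|\varphi_2(J_n)|\to0$. Their length necessarily tends to $0$. Let $J_n'$ be the arc of the same length on the other side of $J_n$.

Fix $\vare>0$ and take $M$ from Lemma~\ref{lem:tight}. Let $\mc B_n$ be the set of homeomorphisms that are $M$-balanced on $I_n,J_n,J_n'$. Then $\m P(\mc B_n)\ge1-\vare$ for large $n$. On the other hand, apply Lemma~\ref{lem:rotate} to $\Theta=\varphi_1\circ\psi$ and the images of the three arcs under $\varphi_2$. By the rotation invariance of $\m P$,
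\[
\m P(\varphi_1\circ\psi\circ\varphi_2\in\mc B_n)\le16M^2\,\frac{|\varphi_2(I_n)|}{|\varphi_2(J_n)|}\longrightarrow0 .
\]
Since $\vare$ is arbitrary, the two laws are mutually singular.
\end{proof}

\end{document}
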